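\documentclass[a4paper,pre,onecolumn,amsmath,amssymb,notitlepage]{revtex4-1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\RE}{\mathop{\rm Re}}
\newcommand{\IM}{\mathop{\rm Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\square$\medskip}

\begin{document}

\title{Shilnikov chaos of solitons in a damped-driven nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parametrically driven damped nonlinear Schr\"odinger equation on the line is
proved to have temporally chaotic solitons, and infinitely many time-periodic
ones, for an open set of parameters. Barashenkov, Zemlyanaya and van Heerden
attributed the chaos seen in this equation to a homoclinic orbit. They conjectured
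that Shilnikov's theorem survives when the leading pair of stable eigenvalues is
replaced by continuous spectrum. We prove this conjecture without any genericity
assumption. We then show that every sufficiently weak driver admits a damping at
which an orbit homoclinic up to sign exists and satisfies the Shilnikov
inequality. Both results rest on a proof that such an orbit must radiate.
\end{abstract}

\maketitle

\section{Introduction}

A soliton whose losses are made up by a resonant pump need not settle to a steady
shape. It may pulsate, periodically or irregularly, while remaining localised.
A standard model of this behaviour in fluids, magnets and optical fibres is
\be
i\psi_t+\psi_{xx}+2|\psi|^2\psi-\psi=h\psi^*-i\gamma\psi ,
\qquad -\infty<x<\infty,
\label{NLS}
\ee
with driving strength $h$ and damping $\gamma$.

Equation \eqref{NLS} has two explicit stationary solitons, $\psi_+$ and the always
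unstable $\psi_-$ \cite{BBK}. Small oscillations about $\psi_+$ near its Hopf
bifurcation have been studied analytically \cite{ABP,CP}. Large oscillations and
chaos are known from simulations \cite{Bondila}, and a reduction that retains only
long-wave radiation does not fully account for them \cite{SB}. Barashenkov,
Zemlyanaya and van Heerden \cite{BZH} continued the periodic solitons numerically
and saw them approach an orbit homoclinic to $\psi_-$. They proposed that this
orbit generates chaos by Shilnikov's mechanism \cite{Shil}. They also pointed out
that they had no proof, since the leading stable spectrum of $\psi_-$ is continuous.

The closest rigorous results known to us rely on discrete leading eigenvalues.
Shilnikov orbits and horseshoes have been constructed for perturbed Schr\"odinger
equations on a circle \cite{LMSW}. Li's general theorem \cite{Li} assumes pure point
spectrum, an isolated leading pair, a smooth linearisation and several
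nondegeneracy conditions. The chaotic soliton pairs of the Ginzburg-Landau equation
\cite{TZ} are obtained by reduction to ordinary differential equations.

Our aim is to prove the conjecture of Ref.~\cite{BZH}, and then to establish chaos
in Eq.~\eqref{NLS} without numerical input. The second task requires showing that a
separatrix splits in a singular limit. Such splittings are usually established
under the condition that a Stokes constant is nonzero \cite{Stokes}. We use
instead an argument about spatial tails, which needs no such condition.

Section \ref{BG} fixes the notation and states the two theorems. Section \ref{Rad}
analyses the radiation of a homoclinic orbit. The periodic and chaotic solitons
are constructed in section \ref{BVP}, and the orbit itself in section \ref{Weak}.
Section \ref{DC} discusses the results and their limits. The spectral facts we
need are proved in the Appendix.

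\section{Loops of the unstable soliton: the background}
\label{BG}

Throughout, $0\le\gamma<h<1$. Let
\[
\eta=\sqrt{h^2-\gamma^2},\quad A^2=1-\eta,\quad
\theta_-=\frac\pi2-\frac12\arcsin\frac\gamma h,\quad
\epsilon=\frac{2\eta}{A^2},\quad \Gamma=\frac{\gamma}{A^2}.
\]
The substitution $\psi=Ae^{-i\theta_-}\phi(Ax,A^2t)$, with $\phi=u+iv$, takes
Eq.~\eqref{NLS} to
\be
u_t=(-\partial_x^2+1+\epsilon-2|\phi|^2)v,\qquad
v_t=-(-\partial_x^2+1-2|\phi|^2)u-2\Gamma v.
\label{uv}
\ee
The soliton $\psi_-$ becomes $Q={\rm sech}\,x$, and the inequality $h<1$ becomes
$\omega_0^2\equiv1+\epsilon-\Gamma^2>0$.

We abbreviate \eqref{uv} to $\phi_t={\cal D}\phi+G(\phi)$, where
${\cal D}(u,v)=(-v_{xx},u_{xx})$ and $G$ is an odd polynomial map. The phase space
$X$ consists of even pairs $(u,v)$ in the Sobolev space $H^1$. Its norm is
$\|\cdot\|$, while $(\cdot,\cdot)$ is the real $L^2$ product. Since $H^1$ is an
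algebra and ${\cal D}$ generates a unitary group, solutions on bounded time
intervals depend analytically on their data and on the coefficients of $G$. In
analytic continuations, $u$ and $v$ are complex and $|\phi|^2$ means $u^2+v^2$.

The linearisation about either of $\pm Q$ is
\[
\cL=\begin{pmatrix}0&L_0+\epsilon\\-L_1&-2\Gamma\end{pmatrix},\qquad
L_0=-\partial_x^2+1-2Q^2,\quad L_1=-\partial_x^2+1-6Q^2 .
\]
For $f=(p,q)$ and $\tilde f=(\tilde p,\tilde q)$, put
$\Omega(f,\tilde f)=(p,\tilde q)-(q,\tilde p)$. The matrix $G'(\phi)$ has trace
$-2\Gamma$. Hence $e^{2\Gamma t}\Omega(f,\tilde f)$ is constant for any two
solutions of the equation linearised about any orbit. The Appendix establishes
three properties of $\cL$.

(i) $X=\mathbb Re_1\oplus\mathbb Re_2\oplus X_c$, where $\cL e_j=\lambda_je_j$ and
$\lambda_{1,2}=-\Gamma\pm\sqrt{\Gamma^2+\Lambda^2}$ with $\Lambda>0$. Moreover
$\Omega(e_j,X_c)=0$ and $\Omega(e_1,e_2)\ne0$. The three projections are denoted
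$P_1$, $P_2$, $P_c$.

(ii) There is a real-linear isomorphism $f\mapsto Z_f$ of $X_c$ onto a complex
Hilbert space that turns $e^{t\cL}$ into $e^{-\Gamma t-itW}$, with $W\ge\omega_0$
self-adjoint. On $X_c$ one has
$\Omega(f,\tilde f)=\IM\langle Z_f,W^{-1}Z_{\tilde f}\rangle$.

(iii) $W$ has no eigenvalues. Its absolutely continuous part is unitarily
equivalent to multiplication by $\omega$ in $L^2(\omega_0,\infty)$.

A {\it loop} is a nonstationary solution $\phi_*$ that tends in $X$ to $Q$ as
$t\to-\infty$ and to $\sigma Q$ as $t\to\infty$, where $\sigma=\pm1$. For
$\sigma=1$ it is a homoclinic orbit. For $\sigma=-1$ it is homoclinic modulo the
symmetry $\psi\to-\psi$. Evenness costs nothing here, because the unstable manifold
of $Q$ is one-dimensional and consists of even functions. The Shilnikov inequality
proposed in Ref.~\cite{BZH} reads $\lambda_1>\Gamma$ in our units.

\begin{theorem}
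\label{T1}
Suppose that a loop exists at some $0<\gamma<h<1$, and that $\lambda_1>\Gamma$.
Let $N\ge2$ and $d>0$. Then there are disjoint compact intervals $J_1,\dots,J_N$,
as far out on the positive axis as desired, a number $\tau>0$, and a neighbourhood
of $(\gamma,h)$ throughout which the following holds.

(a) For every sequence $(i_j)\in\{1,\dots,N\}^{\mathbb Z}$ there are a solution
$\phi$ of \eqref{uv} and times $t_j$ such that
\[
t_{j+1}-t_j\in J_{i_j},\qquad
\|\phi(t)-\sigma^j\phi_*(t-t_j)\|<d\quad\text{for } t_j-\tau\le t\le t_{j+1}-\tau .
\]

(b) Periodic sequences are realised by time-periodic solutions, and infinitely
many distinct periodic orbits arise in this way.

(c) These solutions lie in a compact invariant subset of $X$ on which the flow has
positive topological entropy.
\end{theorem}

\begin{theorem}
\label{T2}
For every sufficiently small $h>0$ there is a $\gamma_*\in(0,h)$ at which a loop
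with $\sigma=-1$ exists and $\lambda_1>\Gamma$. It can be chosen so that
$\gamma_*/h\to0$ as $h\to0$. Consequently, the conclusions of Theorem \ref{T1} hold
on an open set of parameters that meets every line $h={\rm const}$ with $h$ small.
\end{theorem}

Compactness in $X$ implies that the solutions in Theorem \ref{T1} tend to zero as
$|x|\to\infty$ uniformly in time. This is the sense in which we call them solitons.

\section{Radiation from the loop}
\label{Rad}

\subsection{The two one-dimensional manifolds}

In this subsection and the next, $\Gamma=0$ is allowed. We begin with an instance
of the parametrisation method \cite{CFL}.

\begin{lemma}
\label{series}
For $j=1,2$ there is a series $\Psi_j(z)=Q+ze_j+\sum_{n\ge2}z^n\phi_n$ such that
$\Psi_j(ce^{\lambda_jt})$ solves \eqref{uv}. For small $|z|$ it converges in the
norm $\|\cosh(\beta_0x)\,\cdot\,\|$, with some $\beta_0>0$. Any solution with
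$\phi-Q=O(e^{-\beta t})$ as $t\to\infty$, where $\beta>\Gamma$, equals
$\Psi_2(ce^{\lambda_2t})$ for large $t$. If $\Gamma>0$, any solution tending to $Q$
as $t\to-\infty$ equals $\Psi_1(ce^{\lambda_1t})$ for large negative $t$.
\end{lemma}

\begin{pf}
The coefficients obey $(n\lambda_j-\cL)\phi_n=N_n$, where $N_n$ is a sum of
quadratic and cubic terms in the earlier coefficients. By (i) and (ii), the
resolvent $(n\lambda_j-\cL)^{-1}$ has norm $O(1/n)$ in $X$ for $n\ge2$. It is
therefore uniformly bounded from $H^1$ to $H^3$. Conjugation by
$\cosh(\beta_0x)/[1+c\cosh(\beta_0x)]$ changes $\cL$ by an operator of norm
$O(\beta_0)$ from $H^3$ to $H^1$, uniformly in $c>0$. Letting $c\to0$, we find that
the resolvents are uniformly bounded in the weighted norm if $\beta_0$ is small
(this is the Combes-Thomas argument \cite{RS}). The eigenfunction $e_j$ decays
exponentially, since $\lambda_j$ lies off the continuous spectrum. The weighted
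space is an algebra, so the series is majorised by the small root $y(z)$ of
$y=C(z+y^2+y^3)$.

The last two assertions follow from uniqueness in the Lyapunov-Perron integral
equation. A solution with the stated behaviour is determined by its $e_j$ component
at one remote time, and the series realises all small values of that component.
\end{pf}

The bound $O(1/n)$ survives small bounded perturbations of $\cL$. As an $X$-valued
function, $\Psi_j$ therefore depends analytically on parameters.

\subsection{Absence of radiationless loops}

\begin{lemma}
\label{liouville}
No solution of \eqref{uv} equals $\Psi_1(c_1e^{\lambda_1t})$, $c_1\neq0$, for large
negative $t$ and $\pm\Psi_2(c_2e^{\lambda_2t})$ for large positive $t$.
\end{lemma}

\begin{pf}
Suppose $\phi$ is such a solution. As in proofs of the absence of embedded
eigenvalues \cite{RS}, we shall improve its spatial decay indefinitely. Let
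\[
\cO(R,d)=\{t\in\mathbb C:\ |\RE t|\ge R\ \text{ or }\ |\IM t|\le d\}.
\]
The two series continue $\phi$ to the half-planes $\pm\RE t\ge R$ for large $R$.
Applying the real-time flow to the data $\phi(-R+\zeta)$, with $\zeta$ small and
complex, continues it to a strip. Thus $\phi$ is bounded and analytic on some
$\cO(R,d)$, and it is $O(e^{-\beta_0|x|})$ on the half-planes. At each fixed $x$,
apply the two-constants theorem in the rectangle between the half-planes. After $d$
is halved, this gives $|\phi|\le Ce^{-\beta_1|x|}$ on all of $\cO(R,d)$, with some
$\beta_1>0$.

The derivative $w=\phi_t$ has the same decay on a smaller domain. Its Fourier
transform in $x$ satisfies
\be
\hat w_t={\cal A}(k)\hat w+\hat g,\qquad
{\cal A}(k)=\begin{pmatrix}0&1+\epsilon+k^2\\-1-k^2&-2\Gamma\end{pmatrix},
\label{what}
\ee
where $|g|\le Ce^{-2\beta_1|x|}|w|$. The eigenvalues of ${\cal A}(k)$ are
$-\Gamma\pm i\omega(k)$, with
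\be
\omega(k)^2=(1+k^2)(1+\epsilon+k^2)-\Gamma^2 .
\label{disp}
\ee
For large $k$ in a horizontal strip, $\omega=k^2+O(1)$ and the eigenprojections are
bounded.

Assume that $|w|\le Ce^{-\beta|x|}$ on $\cO(R,d)$. We claim that
$|w|\le C'e^{-(\beta+\beta_1)|x|}$ on $\cO(R+1,d/2)$. The function $\hat g$ is
bounded and analytic near the strip $|\IM k|\le\beta+\beta_1$. In the left
half-plane $g=\sum_{n\ge1}g_ne^{n\lambda_1t}$, and Cauchy's estimate gives
$|\hat g_n|\le Ce^{n\lambda_1R}$ in this strip. For real $k$ and $\RE t\le-R-1$,
\be
\hat w(k,t)=\sum_{n\ge1}e^{n\lambda_1t}\,[n\lambda_1-{\cal A}(k)]^{-1}\hat g_n(k).
\label{left}
\ee
For large $k$ in the strip the inverse matrices are $O(|k|^{-2})$, uniformly in
$n$. For bounded $k$ they are $O(1/n)$, apart from finitely many $n$. So
\eqref{left} continues $\hat w$ meromorphically to the strip. Equation \eqref{what}
extends this continuation to all $t\in\cO(R+1,d)$. For $\RE t\ge R+1$ it must agree
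with the analogous series in $e^{n\lambda_2t}$.

Consider a singular Laurent coefficient of $\hat w$ at a point of the strip. It is
analytic in $t$. On the left it is a finite combination of the exponentials
$e^{n\lambda_1t}$, and on the right a finite combination of the $e^{n\lambda_2t}$,
with $n\ge1$ in both. Since $\lambda_2<0<\lambda_1$, it vanishes. Hence $\hat w$
has no poles.

It remains to bound $\hat w$ for large $k$ when $|\RE t|\le R+1$ and
$|\IM t|\le d/2$. Integrate the component of \eqref{what} with eigenvalue
$-\Gamma\pm i\omega$ along the segment from $-R-2\mp id$ to $t$. For $t'$ on this
segment, $\pm\IM(t-t')\ge c|t-t'|$, so the propagator is at most
$e^{-c'|k|^2|t-t'|}$. This gives $\hat w=O(|k|^{-2})$. Thus
$|\hat w|\le C/(1+|k|^2)$ in the whole strip, uniformly on $\cO(R+1,d/2)$. A shift
of contour in the inverse transform proves the claim.

By induction, the first coefficient $c_1\lambda_1e_1(x)$ of $w$ decays faster than
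every exponential. This is impossible for a nonzero solution of a linear ordinary
differential system with bounded coefficients.
\end{pf}

\subsection{Outgoing and incoming waves}

From here to the end of section \ref{BVP} we assume the hypotheses of Theorem
\ref{T1}. By the stable manifold theorem, $\sigma\phi_*-Q=O(e^{-3\Gamma t/4})$ as
$t\to\infty$. Insert this twice in Duhamel's formula, integrating the $P_1$ and
$P_c$ components from $+\infty$. Since $\lambda_2<-2\Gamma$, the result is
\be
\sigma\phi_*(t)-Q=e^{t\cL}b+O(e^{-2\Gamma t}),\qquad b\in X_c .
\label{b}
\ee
Lemmas \ref{series} and \ref{liouville} show that the outgoing wave $b$ is nonzero.

The linearisation about the loop is $w_t=\cL(t)w$, with
$\cL(t)={\cal D}+G'(\phi_*(t))$. We denote its evolution operator by $\cM(t,s)$.
The norm of $\cL(t)-\cL$ is $O(e^{\lambda_1t})$ for $t\le0$ and $O(e^{-\Gamma t})$
for $t\ge0$. Exponential dichotomies persist under such perturbations \cite{CL}.
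That is, each half-line carries invariant projections $\Pi(t)$ of corank one, with
$\Pi(t)\to1-P_1$ as $|t|\to\infty$. The operator $\cM(t,s)\Pi(s)$ for $t\ge s$, and
$\cM(t,s)[1-\Pi(s)]$ for $t\le s$, is $O(e^{-c|t-s|})$. For $t\le0$ the kernel of
$\Pi$ is spanned by $\dot\phi_*$, and the range of $\Pi(-0)$ may be any closed
complement. We take it to be the kernel of the functional $m(f)=(\dot\phi_*(0),f)$.

The Volterra equation
\[
y(t)=e^{\lambda_2t}e_2-\int_t^\infty e^{(t-s)\cL}[\cL(s)-\cL]\,y(s)\,ds
\]
defines a nonzero solution of the linearised equation, with $y=O(e^{\lambda_2t})$
as $t\to\infty$. The functional $\ell_t(f)=e^{2\Gamma t}\Omega(y(t),f)$ is
conserved on solutions, and its norm is $O(e^{-\lambda_1t})$ for $t\ge0$. It
therefore annihilates $\dot\phi_*$, and its kernel at $t=0$ is the range of
$\Pi(+0)$.

Now let $t\to-\infty$. From $\Omega(y,\dot\phi_*)=0$ and (i) we have
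$\|P_2y\|\le Ce^{\lambda_1t}\|y\|$. Gronwall's inequality for $(1-P_2)y$ then gives
$y=O(e^{-\Gamma t})$, and Duhamel's formula gives
\be
y(t)=e^{t\cL}a+O(e^{(\lambda_1-\Gamma)t}),\qquad a\in X_c .
\label{a}
\ee
In particular $\|\ell_t\|=O(e^{\Gamma t})$ for $t\le0$. The incoming wave $a$ is
nonzero as well. Otherwise $y$ would decay as $t\to-\infty$ and would be a multiple
of $\dot\phi_*$. Then $\sigma\phi_*-Q$ would be $O(e^{\lambda_2t})$, contrary to
$b\neq0$.

Successive passages along the loop will interact through the function
\be
F(t)=e^{\Gamma t}\Omega(a,e^{t\cL}b)=\IM\langle Z_a,W^{-1}e^{-itW}Z_b\rangle .
\label{F}
\ee
Both $F$ and $F'$ are bounded. In Shilnikov's problem the corresponding function
is a sinusoid. Here we must first exclude the possibility that $a$ and $b$ occupy
disjoint sets of frequencies, which would make $F$ vanish.

\subsection{The frequencies of the radiation}

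\begin{lemma}
\label{nonzero}
$F(t)=\int e^{-i\omega t}\tilde F(\omega)\,d\omega$, where $\tilde F$ is
integrable, vanishes for $|\omega|<\omega_0$, and is not zero almost everywhere.
\end{lemma}

\begin{pf}
Write $f^\alpha(x)=f(e^\alpha x)$. Call $f$ {\it dilation analytic} if
$\alpha\mapsto f^\alpha$ extends analytically to complex $\alpha$ near zero, with
values in the complexified $X$. The soliton $Q$ has this property. We first show
that $b$ has it too, by treating the scaling as a parameter (cf.\ \cite{Ang}).

For real $\alpha$, the rescaled loop $\phi_*(e^\alpha x,e^{2\alpha}t)$ solves
\be
\phi_t={\cal D}\phi+e^{2\alpha}G(\phi).
\label{resc}
\ee
The linearisation $\cL^\alpha={\cal D}+e^{2\alpha}G'(Q^\alpha)$ differs from $\cL$
by a bounded operator, analytic in $\alpha$. So $e^{\cL^\alpha}$ is analytic in
operator norm, and so are its spectral projections $P^\alpha_{1,2,c}$. For small
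complex $\alpha$ we have
$\|e^{t\cL^\alpha}P_c^\alpha\|\le Ce^{-\Gamma t+\Gamma|t|/8}$.

Normalise the unstable eigenvector $(p,q)$ of $\cL^\alpha$ by
$\int(p^2+q^2)\,dx=e^{-\alpha}(e_1,e_1)$. It is then analytic in $\alpha$ and
equals $e_1^\alpha$ for real $\alpha$. The series $\Psi_1$, followed by the flow of
\eqref{resc}, continues the rescaled loop analytically in $\alpha$ up to any fixed
time $t_1$.

Take $t_1$ large. Solve the Lyapunov-Perron equation for the stable manifold of
$Q^\alpha$ on $t\ge t_1$, prescribing the stable component of
$\sigma\phi(t_1)-Q^\alpha$. The solution $f(t;\alpha)$ is analytic in $\alpha$ and
uniformly $O(e^{-3\Gamma t/4})$. For real $\alpha$ it equals $\sigma\phi-Q^\alpha$
on the rescaled loop, by uniqueness. The time derivative of
$e^{-t\cL^\alpha}P_c^\alpha f(t;\alpha)$ is $O(e^{9\Gamma t/8-3\Gamma t/2})$. Hence
this quantity converges uniformly as $t\to\infty$. Its limit is analytic and equals
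$b^\alpha$ for real $\alpha$.

Next we use the argument of Aguilar and Combes \cite{AC}. Let $f\in X_c$ be
dilation analytic, and let $\nu_f$ be the spectral measure of $Z_f$ for $W$. For
$z$ in the open first quadrant and real $\alpha$, property (ii) and a change of
variable give
\be
-\int\frac{d\nu_f(\omega)}{z^2+\omega^2}
=\Omega\big(f,(z-\Gamma-\cL)^{-1}f\big)
=e^\alpha\Omega\big(f^\alpha,(z-\Gamma-e^{-2\alpha}\cL^\alpha)^{-1}f^\alpha\big).
\label{AC}
\ee
Here $\Omega$ is extended bilinearly. For $z$ in a small disc, the identity extends
to small complex $\alpha$. Fix such an $\alpha$ with $\IM\alpha<0$.

The operator $\Gamma+e^{-2\alpha}\cL^\alpha$ is a relatively compact perturbation
of one with constant coefficients. The spectrum of the latter consists of the two
arcs $\pm i\omega(e^{-\alpha}k)$, $k\ge0$. By \eqref{disp}, these run from
$\pm i\omega_0$ into the open second and fourth quadrants. By the analytic Fredholm
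theorem, the right-hand side of \eqref{AC} is meromorphic off the arcs. The
Stieltjes transform on the left therefore continues meromorphically across
$i(\omega_0,\infty)$. By (iii), $\nu_f$ has no atoms. Stieltjes inversion now shows
that $\nu_f$ is absolutely continuous, with a density that is meromorphic near
$(\omega_0,\infty)$. If $f\ne0$, this density is positive almost everywhere.

Linear combinations of the Gaussians $e^{-cx^2}$ are dense in $X$, and their images
under $P_c$ are dilation analytic. So $W$ is purely absolutely continuous. In the
representation (iii), $Z_b$ is nonzero almost everywhere, and $Z_a$ is nonzero on a
set of positive measure. The lemma follows from \eqref{F}, with
$\tilde F(\omega)=Z_a^*Z_b/(2i\omega)$ for $\omega>\omega_0$ and
$\tilde F(-\omega)=\tilde F(\omega)^*$.
\end{pf}

\subsection{Sign changes of the interaction}

A real function with a gap in its spectrum has to oscillate \cite{EN}. We need a
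version of this principle that controls the amplitude.

\begin{lemma}
\label{osc}
For any $N$ and $\delta>0$, there are arbitrarily large $T$ such that the window
$[T,(1+\delta)T]$ contains $2N$ points at which $F$ alternates in sign and
$|F|\ge e^{-\delta T}$.
\end{lemma}

\begin{pf}
For $\IM\zeta>0$,
\[
\int_0^\infty e^{i\zeta t}F(t)\,dt=i\int\frac{\tilde F(\omega)\,d\omega}{\zeta-\omega}.
\]
The right-hand side is analytic on the connected complement of the cuts
$|\omega|\ge\omega_0$. If $F$ were $O(e^{-ct})$, the left-hand side would be
analytic across the cuts, and the jump $\tilde F$ would vanish. So there is a
sequence $S\to\infty$ with $|F(S)|=e^{-o(S)}$. Choose $T$ so that $S$ is the centre
of the window.

Suppose the required points do not exist. Then there is a polynomial $P$ of degree
below $2N$, with leading coefficient $\pm1$ and roots in the window, such that
$PF\ge0$ at all points of the window where $|F|\ge e^{-\delta T}$. Put
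\[
K(t)=\Big(\frac{\sin\varphi}{\varphi}\Big)^{2l},\qquad
\varphi=\frac{\omega_0(t-S)}{2l},\qquad
l=\Big\lfloor\frac{\omega_0\delta T}{8}\Big\rfloor .
\]
The Fourier transform of $KP$ is supported in $[-\omega_0,\omega_0]$. Hence
$\int KPF\,dt=0$.

Outside the window $|\varphi|\ge2$, so that region contributes at most
$4^{-l}T^{O(1)}$ in modulus. Inside the window, the negative contributions total at
most $e^{-\delta T}T^{O(1)}$. On an interval of length $c|F(S)|$ about $S$ we have
$|F|\ge|F(S)|/2$ and $K\ge1/2$. This interval contributes at least
$c'|F(S)|^{2N+1}=e^{-o(T)}$. For large $T$ the integral is therefore positive,
which is a contradiction.
\end{pf}

\section{Periodic and chaotic solitons from a boundary-value problem}
\label{BVP}

\subsection{Joining copies of the loop}

We prove Theorem \ref{T1} by Lin's method \cite{Lin}. For large $T$, set
\be
\tau=\frac{\Gamma T}{\lambda_1+\Gamma},\qquad
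\varrho=e^{-\lambda_1\tau}=e^{-\Gamma(T-\tau)},\qquad
\varrho^2=e^{-(\Gamma+c_0)T},\quad
c_0=\Gamma\,\frac{\lambda_1-\Gamma}{\lambda_1+\Gamma}.
\label{rho}
\ee
The Shilnikov inequality says that $c_0>0$. Fix $0<\delta<c_0/(1+\Gamma)$. Take any
sequence $T_j\in[T,(1+\delta)T]$, $j\in\mathbb Z$, and put $\tau_j=T_j-\tau$,
$t_0=0$, $t_{j+1}=t_j+T_j$. We allow $\epsilon$ and $\Gamma$ in the equation to
differ from their values at the loop by at most $\varrho^2$, and write $\tilde G$
for the perturbed map. All other symbols refer to the unperturbed values.

Seek the solution in the form
\be
\phi(t_j+t)=\sigma^j[\phi_*(t)+w_j(t)],\qquad -\tau\le t\le\tau_j .
\label{ansatz}
\ee
Choose $z\in\ker\Pi(+0)$ with $\ell_0(z)=1$, and permit a jump along $z$ at $t=0$.
The boundary-value problem is
\begin{gather}
\dot w_j=\cL(t)w_j+f_j,\qquad
f_j=\tilde G(\phi_*+w_j)-G(\phi_*)-G'(\phi_*)w_j,\label{bvp1}\\
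m(w_j(-0))=0,\qquad w_j(-0)-w_j(+0)=\xi_jz,\label{bvp2}\\
\sigma w_{j+1}(-\tau)-w_j(\tau_j)=\phi_*(\tau_j)-\sigma\phi_*(-\tau).\label{bvp3}
\end{gather}
The right-hand side of \eqref{bvp3} is $O(\varrho)$. On a ball
$\|w_j\|\le C\varrho$, the term $f_j$ is $O(\varrho^2)$ and has Lipschitz constant
$O(\varrho)$.

The operators
\[
{\cal G}_{t'}^{t''}f(t)=\int_{t'}^t\cM(t,s)\Pi(s)f(s)\,ds
-\int_t^{t''}\cM(t,s)[1-\Pi(s)]f(s)\,ds
\]
are uniformly bounded in the supremum norm on each half-line. Equations
\eqref{bvp1} and \eqref{bvp2} are equivalent to
\begin{align*}
w_j(t)&=\cM(t,-\tau)c_j^-+{\cal G}_{-\tau}^0f_j(t),&&t<0,\\
w_j(t)&=\cM(t,0)\Pi(+0)w_j(-0)+\cM(t,\tau_j)c_j^++{\cal G}_0^{\tau_j}f_j(t),&&t>0,
\end{align*}
with $c_j^-$ in the range of $\Pi(-\tau)$ and $c_j^+$ in the kernel of
$\Pi(\tau_j)$. Condition \eqref{bvp3} equates $\sigma c_{j+1}^--c_j^+$ to its
$O(\varrho)$ right-hand side plus terms linear in $f_j$, $f_{j+1}$ and $c_j^-$. The
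first two have bounded coefficients, and the third has a coefficient $O(e^{-cT})$.

Both $\Pi(-\tau)$ and $\Pi(\tau_j)$ are close to $1-P_1$. The matching condition
can therefore be solved for $c_{j+1}^-$ and $c_j^+$, with uniform bounds. Together
with the two formulas above, this defines a map of sequences $(w_j,c_j^-)$. For
large $T$ it is a contraction of a ball of radius $C\varrho$ in the supremum norm.
The problem thus has a unique solution with $w_j=O(\varrho)$.

Extend each $w_j$ as a constant beyond $\tau_j$. The $j$th component of any
iterate of the map, started from zero, depends continuously on finitely many $T_i$.
The iterates converge uniformly, so $w_j$ and $\xi_j$ are continuous functions of
$(T_i)$ in the product topology. By uniqueness, shifting $(T_i)$ shifts $(w_j)$ and
$(\xi_j)$.

\subsection{The jumps}

Since $\frac{d}{dt}\ell_t(w_j)=\ell_t(f_j)$, we have
\[
\xi_j=\ell_{-\tau}(w_j(-\tau))-\ell_{\tau_j}(w_j(\tau_j))
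+\int_{-\tau}^{\tau_j}\ell_t(f_j)\,dt .
\]
The last two terms are $O(\varrho^2)$, because $e^{-\lambda_1\tau_j}\le\varrho$ and
$\|\ell_t\|$ is integrable. By \eqref{a}, the first term is
$\Omega(a,e^{\tau\cL}P_cw_j(-\tau))+O(\varrho^2)$. By \eqref{bvp3},
\[
w_j(-\tau)=[\sigma\phi_*(\tau_{j-1})-Q]-[\phi_*(-\tau)-Q]+\sigma w_{j-1}(\tau_{j-1}).
\]
Apply $P_c$. The first bracket gives $e^{\tau_{j-1}\cL}b+O(\varrho^2)$, by
\eqref{b}. The second gives $O(\varrho^2)$, by Lemma \ref{series}. For the last
term, Duhamel's formula yields
\[
\|P_cw_{j-1}(\tau_{j-1})\|\le Ce^{-\Gamma\tau_{j-1}}\varrho
+C\int_0^{\tau_{j-1}}e^{-\Gamma(\tau_{j-1}-s)}(e^{-\Gamma s}\varrho+\varrho^2)\,ds
=O(T\varrho^2).
\]
Altogether $\xi_j=\Omega(a,e^{T_{j-1}\cL}b)+O(T\varrho^2)$. By \eqref{rho} and the
choice of $\delta$,
\be
e^{\Gamma T_j}\xi_{j+1}=F(T_j)+o(e^{-\delta T}),
\label{bif}
\ee
uniformly in the sequence $(T_i)$ and in the perturbed parameters.

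\subsection{Symbolic dynamics}

Take a large $T$ supplied by Lemma \ref{osc}. Group its $2N$ points into
consecutive pairs, and let $J_1,\dots,J_N$ be the intervals they bound. Given a
sequence $(i_j)$ of period $l$, let $(T_j)$ be $l$-periodic with $T_j\in J_{i_j}$.
By \eqref{bif}, $\xi_{j+1}$ has opposite signs on the two faces of this
$l$-dimensional box on which $T_j$ is an endpoint. The Poincar\'e-Miranda theorem
gives a point at which all the $\xi_j$ vanish. Then \eqref{ansatz} is a true
solution, and it repeats up to the factor $\sigma^l$. Hence it is periodic.

Let ${\cal Z}$ be the set of all sequences $T_j\in J_1\cup\dots\cup J_N$ for which
every $\xi_j$ is zero. It is compact and shift-invariant. Its image in
$\{1,\dots,N\}^{\mathbb Z}$ is closed and contains all periodic sequences, so it is
the whole space. This proves (a). The orbits \eqref{ansatz} with $(T_j)\in{\cal Z}$,
and their negatives, form a compact invariant set ${\cal K}\subset X$.

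It remains to see that a solution determines its times $t_j$. Choose a ball about
$\phi_*(0)$ so small that $\frac{d}{dt}m(\phi)>0$ in it. This is possible because
$\phi_t$ depends continuously on $\phi$ in $H^{-1}$, and $\dot\phi_*(0)\in H^1$. The
curves $\pm\phi_*(t)$ pass through $\phi_*(0)$ only once, and they tend to $\pm Q$.
So, for large $T$, one of $\pm\phi(t)$ can lie in a sufficiently small concentric
ball only when $t$ is near some $t_j$. On each such passage the equation
$m(\pm\phi-\phi_*(0))=0$ has the single root $t_j$, by \eqref{bvp2}.

It follows that periodic sequences which are not shifts of each other give
different orbits. This proves (b). It also follows that the flow on ${\cal K}$,
taken modulo sign, is conjugate to the suspension of the shift on ${\cal Z}$ with
return time $T_0\le2T$. Its entropy is at least $(\ln N)/(2T)$. This proves (c) and
completes the proof of Theorem \ref{T1}.

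\section{Weak driving: existence of the loop}
\label{Weak}

\subsection{Phase, power and energy}

We now treat $\phi$ as a complex function, and use the variables
\[
\mu=\sqrt\epsilon,\qquad \kappa=\Gamma/\epsilon=\gamma/(2\eta),\qquad s=\mu t .
\]
In this section a prime means $d/ds$. We fix a small absolute constant $\delta$,
then a small $\kappa_0$, and finally take $h$ small. Raising $\gamma$ from zero at
fixed $h$ moves $\kappa$ through $[0,\kappa_0]$, while $\mu^2\le2h/(1-h)$.

The function $Q_1=Q+xQ_x$ satisfies $L_1Q_1=-2Q$ and $(Q,Q_1)=1$. Near the circle
$e^{i\theta}Q$ we may write, uniquely,
\[
\phi=e^{i\theta}(Q+\chi),\qquad \chi=p+iq,\qquad (q,Q_1)=0,\qquad
p=(p,Q)Q_1+p^\perp .
\]
Define $n$ and $r\ge0$ by
\[
\int|\phi|^2dx=2+2\mu n,\qquad
2\mu^2r^2=(p^\perp,L_1p^\perp)+(q,L_0q).
\]
On even functions with $(p^\perp,Q)=(q,Q_1)=0$, the last form is equivalent to the
squared $H^1$ norm \cite{Wein}. Also $(p,Q)=\mu n-\frac12\int|\chi|^2dx$. Hence
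$\|\chi\|$ is comparable to $\mu\rho$, where $\rho=|n|+r$. We work in the region
$|n|\le2$, $r\le1$.

Equations \eqref{uv} give $\frac{d}{dt}\int|\phi|^2dx=2\epsilon(u,v)-4\Gamma(v,v)$.
Pairing the imaginary part of $e^{-i\theta}\phi_t$ with $Q_1$ gives
$\dot\theta\,[1+(p,Q_1)]=2(p,Q)+O(\|\chi\|^2+\epsilon\|v\|)$. Therefore
\be
\theta'=2n+O\big(\mu(\rho+|\sin\theta|)\big),\qquad
n'=\sin2\theta-4\kappa\sin^2\theta+O(\mu\rho).
\label{pend}
\ee
Without the error terms this is a tilted pendulum, a limit of the known adiabatic
equations (see \cite{SB}). The pendulum conserves
\[
I=n^2-\sin^2\theta+\kappa(2\theta-\sin2\theta).
\]

To control $r$ we use an energy centred on one of the equilibria
$\phi_c=e^{i\theta_c}Q$, where $\theta_c=0$ or $\pi$. Put
$\vartheta=\theta-\theta_c$ and
\[
2\epsilon E=H(\phi)-H(Q)+\epsilon(v,v)+2\Gamma(u-\phi_c,v),\qquad
H=\int(|\phi_x|^2+|\phi|^2-|\phi|^4)\,dx .
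\]
Since $H(\phi)-H(Q)=2\mu^2r^2-2(p,Q)^2+O(\|\chi\|^3)$, we have
\be
E=r^2-n^2+\sin^2\vartheta+O\big(\kappa|\vartheta|^3+\mu(\rho^2+\vartheta^2)\big).
\label{E}
\ee
System \eqref{uv} is the Hamiltonian flow of $\epsilon E$ plus the term
$-\Gamma(\phi-\phi_c)$. So $\dot E=-\Gamma\,dE[\phi-\phi_c]$. The last two terms in
the definition of $E$ are quadratic forms in $\phi-\phi_c$. For the remaining part,
phase invariance and $L_0Q=0$ give
\begin{align*}
dH(\phi)[\phi-\phi_c]&=dH(Q+\chi)[\chi+(1-\cos\vartheta)Q+iQ\sin\vartheta]\\
&=2[H(\phi)-H(Q)]+O(\|\chi\|^3+\vartheta^2\|\chi\|+|\vartheta|\,\|\chi\|^2).
\end{align*}
The third error is bounded by the first two. Consequently
\be
E'=-2\kappa\mu E+\kappa\,O(\mu^2\rho^3+\vartheta^2\rho).
\label{Edot}
\ee
The constants in \eqref{pend}--\eqref{Edot} are absolute.

\subsection{The passage from $Q$ to $-Q$}

Take $\theta_c=0$ and follow the orbit $\Psi_1(ce^{\lambda_1t})$, $c=\pm1$. As
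$t\to-\infty$, the vector $e^{-\lambda_1t}(\theta,n,r)$ has a nonzero limit
$(\theta_1,n_1,r_1)$. By \eqref{Edot}, $E=O(e^{3\lambda_1t})$. So \eqref{E} gives
$r_1^2+\theta_1^2=n_1^2[1+O(\mu)]$, and \eqref{pend} gives
\[
(\lambda_1/\mu)\,\theta_1=2n_1+O(\mu n_1),\qquad
(\lambda_1/\mu)\,n_1=2\theta_1+O(\mu n_1).
\]
It follows that $\theta_1=n_1[1+O(\mu)]$, $r_1^2=O(\mu n_1^2)$ and
$\lambda_1=2\mu+O(\mu^2)$. Since $\Gamma=\kappa\mu^2$, the Shilnikov inequality
holds. We choose the branch with $\theta_1>0$. It depends continuously on $\kappa$.

For large negative $s$, this branch satisfies
\be
\tfrac12\sin\theta<n<2\sin\theta,\qquad r<\sin\theta .
\label{boot}
\ee
As long as \eqref{boot} holds and $\theta\le\pi-\delta/4$, we have
$\theta'\ge\frac12\sin\theta\ge c_\delta\theta$ and $I'=O(\mu\theta^2)$. Integrating
this estimate and \eqref{Edot} from $-\infty$ gives $I=O(\mu\theta^2)$ and
$E=O(\kappa\theta^3)$, with constants depending on $\delta$. Hence
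\[
|n^2-\sin^2\theta|+r^2\le C_\delta(\kappa+\mu)\sin^2\theta ,
\]
and \eqref{boot} cannot break down. The orbit therefore crosses
$\theta=\pi-\delta/4$ transversally. We call this moment $s=0$. At $s=0$ we have
$0<n<\delta/2$ and $I=O(\mu)$.

From now on $\theta_c=\pi$. By \eqref{E}, the new energy satisfies
$E(0)=O(\kappa+\mu)$. Put $y_\pm=n\pm\vartheta$. At $s=0$ the orbit is inside the
square
\[
{\cal N}=\{|y_\pm|\le\delta\}=\{|n|+|\vartheta|\le\delta\}.
\]
In this square, Eqs.~\eqref{pend} give
\begin{gather}
y_\pm'=\pm2y_\pm+O\big(\vartheta^2+\mu(\rho+|\vartheta|)\big),\label{ypm}\\
(n\vartheta)'\ge n^2+\vartheta^2-C\mu^2r^2 .\label{vir}
\end{gather}
Use \eqref{vir} to bound $\vartheta^2$ in \eqref{Edot}. For a suitable constant
$C_1$, the quantity $\tilde E=E-C_1\kappa n\vartheta$ then obeys
\[
\tilde E'\le-2\kappa\mu\,[\tilde E-C(\kappa+\mu)].
\]
So $E\le C_\delta(\kappa+\mu)$, and \eqref{E} gives $r^2\le2\delta^2$, however long
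the orbit stays in ${\cal N}$. In particular, the bound $r\le1$ is never reached.

By \eqref{ypm}, the orbit cannot touch the sides $|y_-|=\delta$. If it reaches
$|y_+|=\delta$, it leaves transversally. Let $U_\pm$ be the set of
$\kappa\in[0,\kappa_0]$ for which it leaves through $y_+=\pm\delta$. The sets $U_+$
(overshoot) and $U_-$ (reflection) are disjoint and relatively open.

\subsection{No damping: $\kappa=0$}

Here the two energies coincide and vanish identically. Equation \eqref{E} gives
$r^2+\vartheta^2\le2n^2$ in ${\cal N}$. If $n$ vanished, the orbit would reach the
equilibrium $-Q$ in finite time. So $n$ stays positive. This excludes the side
$y_+=-\delta$, on which $n\le0$.

Suppose the orbit stays in ${\cal N}$ forever. By \eqref{vir},
$(n\vartheta)'\ge\frac12(n^2+\vartheta^2)\ge|n\vartheta|$. Since $n\vartheta$ is
bounded, this forces $-Ce^{-s}\le n\vartheta\le0$. Hence
$\int_s^\infty(n^2+\vartheta^2)\,ds=O(e^{-s})$. The logarithmic derivative of
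$n^2+\vartheta^2$ is bounded, so $n$, $\vartheta$ and $r$ decay exponentially. Then
$\phi\to-Q$ exponentially, which Lemmas \ref{series} and \ref{liouville} forbid.
Therefore $0\in U_+$.

\subsection{Larger damping: $\kappa=\kappa_0$}

As $h\to0$, the pair $(\theta,n)$ converges on bounded intervals of $s$ to a
pendulum orbit with $I=0$. On the line $\theta=\pi$ we have $I\ge2\pi\kappa_0>0$.
So the limiting orbit keeps $\vartheta\le-c<0$. By \eqref{vir} with $\mu=0$, it
leaves ${\cal N}$ in finite time. It does so through $y_+=-\delta$, because
$\vartheta\ge0$ on the opposite side. The exit is transversal, and so
$\kappa_0\in U_-$ for small $h$.

\subsection{Intermediate damping}

Since $[0,\kappa_0]$ is connected, some $\kappa\in(0,\kappa_0)$ belongs to neither
$U_+$ nor $U_-$. For this value the orbit stays in ${\cal N}$ for all $s\ge0$. Let
$\bar y$ and $\bar r$ be the upper limits of $|n|+|\vartheta|$ and of $r$ as
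$s\to\infty$.

Bounded solutions of \eqref{ypm} satisfy
$\bar y\le C[\delta\bar y+\mu(\bar y+\bar r)]$, so $\bar y\le C\mu\bar r$. Since
$\kappa>0$, Eq.~\eqref{Edot} gives $\limsup|E|\le C\mu\bar r^3$. Now \eqref{E}
yields $\bar r^2\le C\mu\bar r^2$. Thus $\bar r=\bar y=0$, and $\phi\to-Q$ in $X$.

We have found a loop, at a damping $0<\gamma_*\le2\kappa_0h$. As $\kappa_0$ may be
taken arbitrarily small, Theorem \ref{T2} is proved.

\section{Discussion and conclusions}
\label{DC}

\subsection{The role of the continuous spectrum}

1. Theorem \ref{T1} confirms the homoclinic explosion proposed in Ref.~\cite{BZH},
under the inequality proposed there. It needs fewer hypotheses than its
finite-dimensional counterpart. In the latter, one assumes that the loop and the
bounded adjoint solution both have components along the leading stable directions.
For Eq.~\eqref{NLS}, Lemmas \ref{liouville} and \ref{nonzero} make this automatic.
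The gap $|\omega|<\omega_0$ supplies the sign changes that a complex pair of
eigenvalues would otherwise provide.

2. Constant symbol sequences give solitons with $\phi(t+T_0)=\sigma\phi(t)$, which
pass along the loop once in the time $T_0$. At the parameters of the loop they
exist for an unbounded set of $T_0$. This agrees with the snaking period curves
computed in Ref.~\cite{BZH}.

3. The loop of Theorem \ref{T2} is absent from the pendulum approximation, in which
any damping reflects the orbit. It exists because radiation makes the undamped
soliton overshoot. It lies in the corner of the attractor chart \cite{Bondila}
where simulations settle on the stationary soliton. Periodic and chaotic solitons
thus exist at arbitrarily weak driving, far below the threshold $h\approx0.064$ of
the oscillatory instability of the undamped $\psi_+$ \cite{BBK}.

\subsection{What remains open}

We have not shown that the chaotic set attracts, and we have not proved the
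period-doubling cascade. The loop we construct has $\sigma=-1$. The loops with
$\sigma=1$ reported in Ref.~\cite{BZH} for $\gamma=0.1$, $0.2$ and $0.265$ fall
under Theorem \ref{T1}, but their existence still rests on computation. Finally, we
expect $\gamma_*$ to be exponentially small in $h^{-1/2}$, whereas we have proved
only that $0<\gamma_*=o(h)$.

\appendix
\section{Spectrum of the soliton $\psi_-$}

The pair of real eigenvalues was found in Refs.~\cite{BBK,BZH}. Properties
(i)--(iii) also require the exclusion of oscillatory modes. All functions below are
even.

Let $M=L_0+\epsilon>0$, and let $B=M^{1/2}L_1M^{1/2}$, a self-adjoint operator with
form domain $H^2$. The variables
\[
Y_0=M^{-1/2}p,\qquad Y_1=M^{1/2}q+\Gamma Y_0
\]
identify $X$ with $H^2\times L^2$ and preserve $\Omega$. They turn the flow of
$\cL+\Gamma$ into $\dot Y_0=Y_1$, $\dot Y_1=-(B-\Gamma^2)Y_0$.

We show below that the only spectrum of $B$ under $1+\epsilon$ is a simple
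eigenvalue $-\Lambda^2<0$. Its eigenvector gives $e_1$ and $e_2$, and its orthogonal
complement gives $X_c$. On the complement put $W=(B-\Gamma^2)^{1/2}$ and
$Z=WY_0+iY_1$. Properties (i) and (ii) then follow.

{\it Spectrum below $1+\epsilon$.} Let $\omega=\sqrt{1+\epsilon}$ and
\[
{\cal Q}=(p,L_1p)+(q,Mq)-2\omega(p,q)
=\int\big[p_x^2+q_x^2-6Q^2p^2-2Q^2q^2+(p-\omega q)^2\big]dx .
\]
At $q=\omega M^{-1}p$ this form equals $(Y_0,(B-\omega^2)Y_0)$. Write
$\bar f=\frac12\int Q^2f\,dx$. Expansion in even Legendre polynomials of $\tanh x$
gives $\int f_x^2\,dx\ge6\int Q^2(f-\bar f)^2dx$. The Cauchy-Schwarz inequality
gives $\int f^2dx\ge3\bar f^{\,2}$. Hence
\[
{\cal Q}\ge-12\bar p^{\,2}-4\bar q^{\,2}+3(\bar p-\omega\bar q)^2
=-(3\bar p+\omega\bar q)^2+4\epsilon\bar q^{\,2}.
\]
So $B-1-\epsilon$ has at most one negative direction. On the other hand,
$(Q,L_1Q)<0$, so $B$ has a negative eigenvalue.

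{\it No eigenvalues $\omega^2\ge1+\epsilon$.} We adapt a positivity argument known
for the undriven equation \cite{Per}. An eigenfunction would give an even $L^2$
solution of
\[
p_{xx}=(1-6Q^2)p+\omega q,\qquad q_{xx}=(1+\epsilon-2Q^2)q+\omega p,\qquad\omega>0 .
\]
At infinity the coefficient matrix has exactly one positive eigenvalue, and the
corresponding eigenvector has positive entries. The coefficients converge
exponentially. So, after a change of sign, $p$ and $q$ are positive for large $x$.
Let $(x_0,\infty)$, $x_0\ge0$, be the largest interval on which both are positive.

Put $S=-Q_x$, which is positive for $x>0$. Since $L_0Q=L_1S=0$, on this interval
\[
(q_xQ-qQ_x)_x=Q(\epsilon q+\omega p)>0,\qquad (p_xS-pS_x)_x=\omega Sq>0 .
\]
Both brackets vanish at infinity, so both are negative. Thus $q/Q$ and $p/S$
decrease, and neither can vanish at a positive $x_0$. It follows that $x_0=0$ and
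$q_x(0)<0$, which contradicts evenness.

{\it Multiplicity.} Let $M_\infty=1+\epsilon-\partial_x^2$. For $s\ge0$, the
difference $(M+s)^{-1}-(M_\infty+s)^{-1}=2(M+s)^{-1}Q^2(M_\infty+s)^{-1}$ has trace
norm $O((1+s)^{-3/2})$. Integration against $s^{-1/2}ds$ shows that
$M^{-1/2}-M_\infty^{-1/2}$ is of trace class. So is
$L_1^{-1}-(1-\partial_x^2)^{-1}$. Hence $B^{-1}=M^{-1/2}L_1^{-1}M^{-1/2}$ differs
from $[(1-\partial_x^2)M_\infty]^{-1}$ by a trace-class operator. By the
Kato-Rosenblum theorem \cite{RS}, the absolutely continuous parts of the two are
unitarily equivalent. Under the cosine transform the second becomes multiplication
by $[(1+k^2)(1+\epsilon+k^2)]^{-1}$, which is strictly monotone for $k>0$. This
proves (iii).

\end{document}
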